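\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{note}[thm]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\G}{\mathbf{G}}

\title{Real transversals of convex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complex subspace of codimension $2$ which meets $2n-4$ tangent lines of a convex curve in $\RP^{n-1}$ is real, and that the number of these subspaces is always the Catalan number predicted by Schubert. Here a curve is convex if no hyperplane meets it more than $n-1$ times. This settles the total reality conjecture of B.\ and M.\ Shapiro for tangent lines of arbitrary convex curves in every dimension, and extends the theorem of Eremenko and Gabrielov on the rational normal curve. We reduce the proof to a nodal domain theorem for planar polygons.
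\end{abstract}

\maketitle

\section{Introduction}
In the 1990s B.\ and M.\ Shapiro conjectured that the Schubert problems posed by the osculating subspaces of a convex curve have only real solutions, see \cite{sedykh-shapiro} and Note \ref{note:general}. For the rational normal curve $(1,x,\dots,x^{n-1})$, Eremenko and Gabrielov \cite{eg1} proved the case of tangent lines, and Mukhin, Tarasov, and Varchenko \cite{mtv} proved all remaining cases. Much less is known about other convex curves. A counterexample in $\RP^3$ was announced in \cite{sedykh-shapiro}, but it rested on a faulty computation, and the conjecture is in fact true in $\RP^3$ \cite{als,corrigendum}. As far as we know, it has remained open in each higher dimension, even for tangent lines. Here we prove it for tangent lines in all dimensions.

A smooth curve in $\RP^{n-1}$, parametrized by an interval or a circle, is \emph{convex} if each hyperplane meets it at most $n-1$ times, counted with multiplicity. A \emph{transversal} of a collection of lines is a complex projective subspace of codimension $2$ which meets all of them. Assume that $n\geq 3$, and put
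$$
N:=2n-4,\qquad\qquad d:=\frac{1}{n-1}\binom{2n-4}{n-2}.
$$
Schubert found that $N$ generic lines have $d$ transversals. When the lines are real, some of the transversals may well fail to be real. Our main result is:

\begin{thm}\label{thm:main}
Let $\Gamma\subset\RP^{n-1}$ be a convex curve. Then the tangent lines of $\Gamma$ at any $N$ distinct points have exactly $d$ transversals. All of them are real and have multiplicity one.
\end{thm}

For example, any $6$ tangent lines of a convex curve in $\RP^4$ are met by exactly $5$ planes, and these planes are real. Theorem \ref{thm:main} follows from a statement about polygons. Call a sequence of at least $n$ vectors $z_j\in\R^n$ \emph{positive} if $\det(z_{j_1},\dots,z_{j_n})>0$ whenever $j_1<\dots<j_n$.

\begin{thm}\label{thm:polygon}
Let $z_1,\dots,z_{2N}\in\R^n$ be a positive sequence, and $\ell_i\subset\RP^{n-1}$ be the line through $z_{2i-1}$ and $z_{2i}$. Then $\ell_1,\dots,\ell_N$ have exactly $d$ transversals. All of them are real and have multiplicity one.
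\end{thm}

Thus the conclusion also holds for secant lines which cut off disjoint arcs of a convex curve. This was known for the rational normal curve \cite{egsv}, and the case $n=4$ of Theorem \ref{thm:polygon} is due to Arkani-Hamed, Lam, and Spradlin \cite{als}.

Our argument resembles the one behind Ghomi's four vertex theorem for locally convex curves \cite{ghomi}, which goes back to Segre \cite{segre} and to Thorbergsson and Umehara \cite{tu}. There a space curve is projected from a point $o$. Its osculating planes through $o$ become inflections of the projection, convexity forces a sign to alternate along these inflections, and a topological theorem on the projected curve counts them. Here we take the unknown transversal as the center of projection. The tangent lines which meet the center then become turning points of a map to $\RP^1$, and convexity forces the direction of this map to alternate between them. To supply the topological count, we generate the curve by cutting the corners of a polygon with $n$ vertices, and project the whole process into the plane. We show that the edges which appear in it form at most $n-1$ regions of constant direction. A real transversal attains this bound. Consequently the way in which its regions group the arcs between the given lines cannot change under deformations. In one explicit configuration we find $d$ different groupings, and a degree argument carries them to every other configuration.

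Several ingredients come from earlier work. Separating real solutions by a noncrossing pattern, and then using continuity, is the plan of Eremenko and Gabrielov \cite{eg1,eg2}. Their pattern is the preimage of the real line under a rational function on the Riemann sphere, and so it is not available for a general convex curve. Our regions are a substitute for it. Counting half turns of a planar polygon under corner cutting is an idea of Saldanha, Shapiro, and Shapiro \cite{sss}, see Note \ref{note:sss}. The explicit configuration consists of widely separated points, as in the work of Sottile \cite{sottile}.

\begin{note}\label{note:general}
The general conjecture concerns $k(n-k)$ points of a convex curve in $\RP^{n-1}$, and the osculating subspaces of dimension $k-1$ at these points. It asserts that every subspace of codimension $k$ which meets all of them is real. Theorem \ref{thm:main} is the case $k=2$. Since the dual of a convex curve is convex \cite{arnold}, the case $k=n-2$ follows too. In particular the conjecture holds for all $k$ in $\RP^4$. We do not prove it for $3\leq k\leq n-3$. In that range the results known to us \cite{mtv,lp,kp} concern the rational normal curve.
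\end{note}

\begin{note}\label{note:ode}
A real linear differential equation of order $n$, with smooth coefficients, is disconjugate on an interval $I$ when its fundamental solutions parametrize a convex curve. So Theorem \ref{thm:main} has the following consequence. If $f$, $g$ are independent complex solutions of such an equation, and $fg'-f'g$ vanishes at $2n-4$ points of $I$, then the span of $f$ and $g$ has a real basis. The theorem of \cite{eg1} corresponds to the equation $f^{(n)}=0$.
\end{note}

\begin{note}\label{note:sss}
The main result of \cite{sss} is that a \emph{real} subspace of codimension $2$ meets at most $N$ tangent lines of a convex curve. We recover this bound in Lemma \ref{lem:alternate}, because we need a refinement of it which describes the case of equality. Lemma \ref{lem:finite} extends the bound to complex subspaces.
\end{note}

\section{Basic Notation and Terminology}
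Let $\G$ be the Grassmannian of subspaces of codimension $2$ in $\C^n$. Each point of $\G$ is the kernel of a surjective linear map $A\colon\C^n\to\C^2$, which is unique up to $\mathrm{GL}_2(\C)$, and we denote the point by $A$ as well. For a real point we take $A$ to be real. We write $[a,b]$ for the determinant of two vectors in the plane. Then $A$ meets the line through $z$ and $z'$ precisely when
\begin{equation}\label{eq:meet}
[Az,Az']=0.
\end{equation}
This equation is linear in the Pl\"ucker coordinates of $A$. In the Pl\"ucker embedding, $\G$ has dimension $N$ and degree $d$. So by B\'ezout's theorem, if $N$ lines have finitely many transversals, then their multiplicities add up to $d$.

A \emph{polygon} is a finite sequence of vectors, called its vertices. Its \emph{edges} are the pairs of consecutive vertices. Polygons are not closed, and their vertices may coincide or vanish. Note that the positive polygons with a given number of vertices form an open set.

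\begin{lem}\label{lem:positive}
\begin{enumerate}
\item[(i)] A positive polygon can be prolonged at either end by a new vertex so that it remains positive.
\item[(ii)] Let $\gamma\colon I\to\R^n$ be a lift of a convex arc, and $x_1<\dots<x_K$ be points of $I$. In the sequence $\gamma(x_1),\dots,\gamma(x_K)$, insert $\gamma(x_i)+\epsilon\gamma'(x_i)$ after some or all of the terms $\gamma(x_i)$. If the result has at least $n$ terms, then it is positive for small $\epsilon>0$, up to a reflection of $\R^n$.
\end{enumerate}
\end{lem}
\begin{proof}
(\emph{i}) Put $z_0:=\sum_{j=1}^n(-\epsilon)^{j-1}z_j$. Consider $\det(z_0,z_{j_1},\dots,z_{j_{n-1}})$, and let $j\geq1$ be the first index missing from $j_1,\dots,j_{n-1}$. The lowest order term of this determinant is $\epsilon^{j-1}$ times one of the given positive determinants. So $z_0$ may be placed at the beginning when $\epsilon>0$ is small. The other end is similar.

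(\emph{ii}) By convexity, $\det(\gamma(u_1),\dots,\gamma(u_n))\neq0$ for $u_1<\dots<u_n$, and we may assume that it is positive. Any $n$ terms of our sequence have determinant $\epsilon^q(\Delta+O(\epsilon))$. Here $\Delta$ is a determinant of vectors $\gamma(x_i)$, of which $q$ are followed by $\gamma'(x_i)$. Passing to the limit in difference quotients shows that $\Delta\geq 0$. If $\Delta=0$, then a hyperplane meets the arc $n$ times, counted with multiplicity, which is impossible.
\end{proof}

We use two operations on polygons. An \emph{insertion} adds a vertex $(1-s)a+sb$, where $0<s<1$, between consecutive vertices $a$, $b$. A \emph{deletion} removes a vertex other than the first or the last. A \emph{cutting sequence} is a sequence of polygons $Q_0,\dots,Q_L$, each of which arises from the previous one by an insertion or a deletion. Linear maps take cutting sequences to cutting sequences.

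A \emph{sweep} inserts one vertex on each edge, and then deletes all old vertices except the first and the last, both in order from left to right. This raises the number of vertices by one. Given $m\geq n$, start with the standard basis of $\R^n$ and perform $m-n$ sweeps. The numbers $s$ used in the insertions make up a point $t$ of an open cube $T_m$. We denote the final polygon by $P(t)$. The next fact is a form of the standard parametrization of the positive Grassmannian. For its interpretation as corner cutting see \cite{gm}.

\begin{lem}\label{lem:sweep}
Each $P(t)$ is positive. Conversely, every positive polygon with $m$ vertices coincides with some $P(t)$, after a linear isomorphism of $\R^n$ and multiplication of its vertices by positive numbers.
\end{lem}
\begin{proof}
Write the vertices as the rows of a matrix. A sweep multiplies this matrix on the left by a $j\times(j-1)$ bidiagonal matrix whose two diagonals are positive. All minors of the latter are nonnegative, and any $j-1$ of its rows are independent. So sweeps preserve positivity, by the Cauchy--Binet formula.

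For the converse we use the following theorem, see \cite{lusztig} and \cite[Thm.~1.1]{bk}. If all maximal minors of an $m\times n$ matrix $Z$ are positive, then its column space is spanned by the first $n$ columns of a totally positive lower unitriangular matrix. Such a matrix factors as $L_mL_{m-1}\cdots L_2$, where $L_j$ is the identity plus positive entries in the positions $(2,1),\dots,(j,j-1)$. Let $B_j$ be the upper left $j\times(j-1)$ block of $L_j$. Then $Z=B_m\cdots B_{n+1}C$ for an invertible $n\times n$ matrix $C$. Rescaling the rows of $B_{n+1},\dots,B_m$ in turn, and absorbing each rescaling in the next factor, we may assume that all their row sums are $1$. Then each $B_j$ is a sweep.
\end{proof}

\section{Nodal Domains of Planar Polygons}
Here we establish the topological count, which may be viewed as an analogue of Courant's nodal domain theorem. Let $Q_0,\dots,Q_L$ be a cutting sequence in $\R^2$. The \emph{sign} of an edge $ab$ is the sign of $[a,b]$, and the edge is \emph{regular} if $[a,b]\neq0$. A regular edge subtends an \emph{angle} in $(0,\pi)$ at the origin.

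Edges of different polygons $Q_l$ will be regarded as distinct objects. Two regular edges with the same sign are \emph{linked} if
\begin{itemize}
\item they are consecutive edges of some $Q_l$, or
\item one belongs to $Q_l$, and the other is an edge of $Q_{l+1}$ which arises from it, i.e., its unchanged copy, one of its two parts after an insertion, or the edge $ac$ which replaces $ab$ and $bc$ after a deletion.
\end{itemize}
The classes of the equivalence relation generated by these links are the \emph{domains} of the sequence. For a domain $D$, let $\Lambda_l(D)\geq 0$ be the sum of the angles of those edges of $Q_l$ which lie in $D$. We make no genericity assumption in the following lemma, and this will be essential.

\begin{lem}\label{lem:courant}
If $Q_0$ has $n$ vertices, then
$$
\sum_D\Big(1+\big\lfloor\Lambda_L(D)/\pi\big\rfloor\Big)\leq n-1,
$$
where the sum is over all domains. In particular there are at most $n-1$ domains.
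\end{lem}
\begin{proof}
View $Q_l$ as a piecewise linear path, and call each component of the preimage of the origin a \emph{passage}. Let $p_l$ be the number of passages, and put
$$
w_l:=p_l+\sum_{D}\Big(1+\big\lfloor\Lambda_l(D)/\pi\big\rfloor\Big),
$$
where $D$ ranges over the domains which contain an edge of one of $Q_0,\dots,Q_l$. A domain with $e\geq1$ edges in $Q_0$ has $\Lambda_0<e\pi$, and so contributes at most $e$ to $w_0$. Each passage of $Q_0$ meets an irregular edge, and no edge meets two passages. Hence $w_0\leq n-1$. It remains to check that $w_{l+1}\leq w_l$.

An insertion changes neither the passages nor the angle sums, and starts no new domain. So consider a deletion which replaces $ab$ and $bc$ by $ac$. Removing the two old edges does not increase any angle sum. Adding $ac$ raises $w$ by at most $1$. Indeed, if $ac$ is regular, then it either starts a new domain or adds less than $\pi$ to the angle sum of an old one. If it is irregular, then it adds at most one passage. There are three cases.

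(\emph{i}) Suppose that $a=0$ or $c=0$. Then $ac$ is irregular, and any zero on it lies in the passage which contains $a$ or $c$. No passage is created or split. So $w$ does not increase.

(\emph{ii}) Suppose that $a,c\neq 0$, and the path $abc$ meets the origin. Then removing this path destroys a passage, which compensates for $ac$.

(\emph{iii}) Suppose that the path $abc$ avoids the origin. Let $\theta_1,\theta_2\in(-\pi,\pi)$ be the oriented angles from $a$ to $b$ and from $b$ to $c$, and put $\theta:=\theta_1+\theta_2$. If $\theta=0$, then $ac$ is irregular and avoids the origin, so it adds nothing. If $0<|\theta|<\pi$, then $ac$ has angle $|\theta|$ and the sign of $\theta$. The old edges with this sign are linked to $ac$, and their total angle is at least $|\theta|$. So again $w$ does not increase. If $|\theta|\geq\pi$, then $ab$ and $bc$ have the same sign and lie in one domain. Their removal lowers its angle sum by at least $\pi$, which compensates for $ac$.
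\end{proof}

A partition of an ordered set is \emph{noncrossing} if there are no elements $i<j<i'<j'$ with $i,i'$ in one class and $j,j'$ in another. The next observation bounds the number of domains from below.

\begin{lem}\label{lem:noncrossing}
Any $K+1$ edges of $Q_L$ whose signs alternate belong to at least $K/2+1$ different domains.
\end{lem}
\begin{proof}
Partition the edges of $Q_l$ by means of the links among $Q_0,\dots,Q_l$, leaving each irregular edge in a class by itself. For $l=0$ the classes are intervals. Each later partition arises from the previous one by adding a singleton, merging the classes of two adjacent elements, and discarding elements. For instance, in a deletion we place $ac$ between $ab$ and $bc$, merge it with those of the two which have its sign, discard $ab$ and $bc$, and merge $ac$ with its new neighbors of the same sign. These operations keep a partition noncrossing. So the domains induce a noncrossing partition of the given $K+1$ edges, in which adjacent elements lie in different classes.

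Such a partition has a class with only one element. Discard this element, and if its two neighbors lie in the same class, discard one of them too. This removes one class and at most two elements, and preserves the stated properties. By induction, a partition with $c$ classes has at most $2c-1$ elements.
\end{proof}

Combining the last three lemmas, we obtain:

\begin{cor}\label{cor:signs}
Let $(z_j)$ be a positive polygon in $\R^n$, and $A\colon\R^n\to\R^2$ be a linear map. Then the sequence $[Az_j,Az_{j+1}]$ changes sign at most $N$ times.\qed
\end{cor}

\section{Transversals and Turning Points}
Now we project from a real transversal. Let $P=(z_0,\dots,z_{2K+1})$ be a positive polygon, where $K\geq2$. The \emph{marked lines} of $P$ are the lines through $z_{2i-1}$ and $z_{2i}$, for $1\leq i\leq K$. Given a real transversal $A$ of these lines, put $y_j:=Az_j$. The edges $g_i:=y_{2i}\,y_{2i+1}$, for $0\leq i\leq K$, will be called the \emph{gaps}, and we set $\delta_i:=[y_{2i},y_{2i+1}]$. The following lemma shows that when $K$ is as large as possible, the projection reverses its direction at each marked line.

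\begin{lem}\label{lem:alternate}
We have $K\leq N$. If $K=N$, then $\delta_{i-1}\delta_i<0$ for $1\leq i\leq N$.
\end{lem}
\begin{proof}
Since $A$ is onto and positivity is an open condition, every planar polygon close to $(y_j)$ is the image under $A$ of a positive polygon. So Corollary \ref{cor:signs} applies to it. Divide the vertices into the groups
$$
\{y_0\},\ \{y_1,y_2\},\ \dots,\ \{y_{2K-1},y_{2K}\},\ \{y_{2K+1}\}.
$$
By \eqref{eq:meet}, each group lies on a line through the origin. Call a perturbation \emph{admissible} if it preserves this property. There are arbitrarily small admissible perturbations for which no $\delta_i$ vanishes: make all vertices nonzero, and rotate the groups so that consecutive lines are distinct.

After any such perturbation, move each $y_{2i}$, for $1\leq i\leq K$, by a much smaller amount so that $[y_{2i-1},y_{2i}]$ has the sign opposite to that of $\delta_{i-1}$. Between $g_{i-1}$ and $g_i$ there is now one sign change if $\delta_{i-1}\delta_i<0$, and there are two otherwise. Hence $K\leq N$. Further, if $K=N$, then the $\delta_i$ alternate in sign for every small admissible perturbation in which none of them vanishes.

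It remains to rule out $\delta_i=0$ when $K=N$. If $y_{2i}$ and $y_{2i+1}$ are nonzero and parallel, perturb as above while keeping their two groups on a common line, so that only $\delta_i$ vanishes. Then rotate one of these groups slightly in either direction. If instead $y_{2i}$ or $y_{2i+1}$ is zero, keep that one vertex at the origin during the perturbation. Then move it slightly in either direction along the line of its group. In both cases $\delta_i$ takes either sign, while the other $\delta_j$ keep fixed nonzero signs. This contradicts the alternation.
\end{proof}

From now on let $T:=T_{2N+2}$, and let $X$ be the set of pairs $(t,A)$ where $t\in T$ and $A$ is a real transversal of the $N$ marked lines of $P(t)$. Applying $A$ to the sweeps which produce $P(t)$ yields a planar cutting sequence, whose first polygon has $n$ vertices. The gaps are regular edges of its last polygon, by Lemma \ref{lem:alternate}. We define the \emph{type} of $(t,A)$ as the partition of $\{0,\dots,N\}$ in which $i$ and $j$ lie in the same class when $g_i$ and $g_j$ lie in the same domain. Composing $A$ with an element of $\mathrm{GL}_2(\R)$ preserves all signs or reverses them all. So the type depends only on the point $A\in\G$ and on $t$.

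Each gap $g_i$ determines an open arc $J_i\subset\RP^1$, which consists of the lines through the origin that meet the interior of $g_i$. The length of $J_i$ is the angle of $g_i$.

\begin{lem}\label{lem:type}
\begin{enumerate}
\item[(i)] The type of each point of $X$ has exactly $n-1$ classes.
\item[(ii)] The type is locally constant on $X$.
\item[(iii)] If $i\neq j$ lie in the same class, then $J_i\cap J_j=\emptyset$.
\end{enumerate}
\end{lem}
\begin{proof}
(\emph{i}) By Lemmas \ref{lem:alternate} and \ref{lem:noncrossing}, the gaps belong to at least $N/2+1=n-1$ domains. By Lemma \ref{lem:courant} there are no more.

(\emph{ii}) The vertices in the cutting sequence depend continuously on $t$ and on a local choice of the map $A$. So regular edges keep their signs under small changes of $(t,A)$, and all links persist. Thus the type at a nearby point of $X$ can differ only by a merging of classes. This is excluded by (\emph{i}).

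(\emph{iii}) Since there are $n-1$ domains, Lemma \ref{lem:courant} shows that each of them has angle sum less than $\pi$ in the last polygon. The same holds after composing $A$ with any element of $\mathrm{GL}_2(\R)$. Suppose that $J_i$ and $J_j$ have a point in common. Compose $A$ with a high power of a linear map for which this point is a repelling fixed point in $\RP^1$. Then the lengths of both arcs become close to $\pi$. So $g_i$ and $g_j$ cannot lie in the same domain.
\end{proof}

Next we exhibit a configuration in which $d$ types occur.

\begin{lem}\label{lem:model}
There exists $t_*\in T$ such that the marked lines of $P(t_*)$ have exactly $d$ transversals. These are real, have multiplicity one, and have distinct types.
\end{lem}
\begin{proof}
Let $\gamma(x):=(1,x,\dots,x^{n-1})$, and $x_i:=R^i$ for $0\leq i\leq N+1$, where $R$ will be large. By Lemma \ref{lem:positive}, the polygon
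$$
z_0:=\gamma(x_0),\quad z_{2i-1}:=\gamma(x_i),\quad z_{2i}:=\gamma(x_i)+\epsilon\gamma'(x_i),\quad z_{2N+1}:=\gamma(x_{N+1}),
$$
where $1\leq i\leq N$, is positive once $\epsilon$ is small relative to $R$. By Lemma \ref{lem:sweep} we may identify it with some $P(t_*)$.

Any $A\in\G$ has the form $A\gamma=(f,g)$, for independent polynomials $f$, $g$ of degree at most $n-1$. It meets the tangent line of $\gamma$ at $x$ if and only if $x$ is a root of $fg'-f'g$. This is a nonzero polynomial of degree at most $N$. So
\begin{equation}\label{eq:none}
\text{no $N+1$ tangent lines of $\gamma$ have a transversal.}
\end{equation}
A projective variety of positive dimension meets every hyperplane. Hence the $N$ marked lines have only finitely many transversals. By B\'ezout's theorem, it now suffices to find $d$ real ones with distinct types.

Consider the sequences $e_1,\dots,e_N\in\{\pm1\}$ such that the numbers $h_i:=1+e_1+\dots+e_i$ are positive, and $h_N=1$. These are the ballot sequences of length $N$, and there are $d$ of them. Fix one, set $h_0:=1$, and put
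$$
f:=\prod_{e_j=-1}\Big(1-\frac{x}{s_jx_j}\Big),\qquad g:=x\prod_{e_j=1}\Big(1-\frac{x}{s_jx_j}\Big),\qquad\phi:=\frac gf,
$$
for real numbers $s_j$ to be determined. Then $\deg f=n-2$ and $\deg g=n-1$. The equations $x_i\phi'(x_i)/\phi(x_i)=0$ read
$$
1+\sum_{j=1}^N\frac{e_j}{1-s_jR^{j-i}}=0,\qquad 1\leq i\leq N.
$$
As long as $s_j\neq0,1$, they extend smoothly to $1/R=0$, where they become $h_{i-1}+e_i/(1-s_i)=0$. The latter system has the nondegenerate solution $s_i=h_i/h_{i-1}$. By the implicit function theorem there is a real solution for all large $R$, which converges to this one. So we obtain a real transversal $A$, with $A\gamma=(f,g)$.

We claim that the type of $A$ determines the sequence $(e_i)$, when $R$ is large. Use $\phi$ as the coordinate on $\RP^1$. Then the end points of $J_i$ are $\phi(x_i)$ and $\phi(x_{i+1})$. The product formula shows that $|\phi(x_{i+1})/\phi(x_i)|$ is comparable to $R^{h_i}$ for $0\leq i<N$. Thus
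$$
|\phi(x_0)|<|\phi(x_1)|<\dots<|\phi(x_N)|.
$$
Suppose that $e_i=1$, which implies $i<N$. Each positive root $s_jx_j$ of $g$ has $1<s_j<R$, and so lies between $x_j$ and $x_{j+1}$. Hence $g(x_i)$ and $g(x_{i+1})$ have opposite signs. Also $y_{2i}$ is a positive multiple of $A\gamma(x_i)$, when $\epsilon$ is small. It follows that $J_i$ contains the point $\phi=0$, and therefore it contains the whole interval $|\phi|<|\phi(x_i)|$. This interval contains an end point of each $J_j$ with $j<i$. So $J_i$ meets all these arcs. By Lemma \ref{lem:type}(iii), $i$ is the least element of its class.

We have found $n-2$ least elements in this way, and $0$ is another one. By Lemma \ref{lem:type}(i) there are no others. Thus, for $i\geq1$, we have $e_i=1$ if and only if $i$ is the least element of its class, which proves the claim.
\end{proof}

\section{Proof of the Main Result}
First we carry the transversals of Lemma \ref{lem:model} to all other configurations.

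\begin{lem}\label{lem:exist}
The lines $\ell_1,\dots,\ell_N$ in Theorem \ref{thm:polygon} have at least $d$ distinct real transversals.
\end{lem}
\begin{proof}
By Lemmas \ref{lem:positive}(i) and \ref{lem:sweep}, we may assume that these are the marked lines of some $P(t)$. The real points of $\G$ form a compact manifold $\G_\R$ of dimension $N$. The $N$ expressions \eqref{eq:meet} define a section $\sigma_t$ of a real vector bundle of rank $N$ over $\G_\R$, namely the sum of $N$ copies of the hyperplane bundle. This section depends continuously on $t$, and its zeros are the real transversals.

Fix one of the $d$ types $\mu$ in Lemma \ref{lem:model}, and let $S_t$ be the set of zeros of $\sigma_t$ which have type $\mu$. By Lemma \ref{lem:type}(ii), $S_t$ is open and closed in the zero set of $\sigma_t$. So it has an open neighborhood $U$ in $\G_\R$ whose closure contains no other zeros. Let $\nu(t)$ be the number of zeros in $U$, modulo $2$, of a small perturbation of $\sigma_t$ which is transverse to the zero section. As usual, this does not depend on $U$ or the perturbation, and it vanishes if $S_t$ is empty.

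By Lemma \ref{lem:type}(ii) and the compactness of $\G_\R$, the same $U$ serves for all $t'$ close to $t$. So $\nu$ is locally constant, and therefore constant, since $T$ is connected. The set $S_{t_*}$ consists of a single nondegenerate zero, by Lemma \ref{lem:model}. Hence $\nu\equiv1$, and $S_t$ is never empty. Thus all $d$ types occur for every $t$.
\end{proof}

It remains to exclude infinite families of complex transversals.

\begin{lem}\label{lem:finite}
Let $Z=(z_1,\dots,z_{2N+2})$ be a positive polygon. Then the $N+1$ lines $\ell_i$ through $z_{2i-1}$ and $z_{2i}$ have no transversal.
\end{lem}
\begin{proof}
The Chow form of $\G$ is a polynomial in the coefficients of $N+1$ linear forms, which vanishes precisely when these forms have a common zero on $\G$ \cite[Ch.~3]{gkz}. Evaluating it on the forms \eqref{eq:meet}, we obtain a polynomial $F$ in the entries of $Z\in(\C^n)^{2N+2}$. It vanishes precisely when the $N+1$ equations \eqref{eq:meet} have a common solution. By \eqref{eq:none}, $F\not\equiv0$. We have to show that $F(Z)\neq0$ for positive $Z$. Let $E$ be any of the coordinate vectors of $(\R^n)^{2N+2}$. So adding $sE$ to $Z$ changes only one entry of one vertex, which belongs to a line $\ell_i$.

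Suppose first that $Z$ is positive and $F(Z)\neq0$. Then the $N$ lines other than $\ell_i$ have finitely many transversals, since otherwise one of these would meet $\ell_i$. By Lemma \ref{lem:exist} and B\'ezout's theorem, these transversals are all real. Now $F(Z+sE)=0$ if and only if one of them satisfies the $i$th equation \eqref{eq:meet} for $Z+sE$. For each transversal, this is an affine equation in $s$ with real coefficients, which fails at $s=0$. So every root $s$ of $F(Z+sE)$ is real. Further, at such a root the $N+1$ lines of $Z+sE$ have a real transversal. So $Z+sE$ is not positive, by Lemmas \ref{lem:positive}(i) and \ref{lem:alternate}. We conclude that if all real polygons within a distance $\rho$ of $Z$ are positive, then $F(Z+sE)\neq0$ for all complex $s$ with $|s|<\rho$.

Suppose now that $Z$ is positive and $F(Z)=0$. Since $F\not\equiv0$, there are positive polygons $Z_k\to Z$ with $F(Z_k)\neq0$. By the last paragraph, the polynomials $s\mapsto F(Z_k+sE)$ have no zeros in a fixed disk about $0$. Their limit vanishes at $s=0$. So it vanishes identically, by Hurwitz's theorem. Applying this to each coordinate vector $E$ in turn, we find that $F$ vanishes on a real cube centered at $Z$. Hence $F\equiv0$, which is a contradiction.
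\end{proof}

Both theorems now follow.

\begin{proof}[Proof of Theorem \ref{thm:polygon}]
By Lemma \ref{lem:positive}(i), we may prolong the given polygon by two vertices, which span a line $\ell_{N+1}$. If the transversals of $\ell_1,\dots,\ell_N$ formed a variety of positive dimension, then one of them would meet $\ell_{N+1}$, contrary to Lemma \ref{lem:finite}. So there are finitely many, and their multiplicities add up to $d$. By Lemma \ref{lem:exist}, at least $d$ of them are real and distinct. Hence there are no others, and each has multiplicity one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Gamma$ is closed, remove a point of it other than the given ones. Lift the resulting arc to a curve $\gamma$ in $\R^n$, and let $x_1<\dots<x_N$ be the parameters of the given points. By Lemma \ref{lem:positive}(ii), we may assume that the vectors $z_{2i-1}:=\gamma(x_i)$ and $z_{2i}:=\gamma(x_i)+\epsilon\gamma'(x_i)$ form a positive polygon. The line through $z_{2i-1}$ and $z_{2i}$ is the tangent line of $\Gamma$ at $x_i$. So Theorem \ref{thm:polygon} completes the proof.
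\end{proof}

\end{document}
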